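\documentclass[12pt]{article}
\usepackage{hyperref,amssymb,amsmath,amsthm}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\eps{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}

\begin{document}
\title{Persistence probabilities for two-type annihilating random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Particles of two types perform random walks on $\Z^d$ and annihilate in pairs of opposite type. For equal initial densities we study the probability that one of the types does not visit the origin up to time $T$. For $d\le3$ it has the exact order $T^{-\theta_d}$, where $\theta_d$ is the persistence exponent of the heat equation. This confirms a prediction of Majumdar, Sire, Bray and Cornell, and gives $T^{-3/16}$ in the plane. For $d\ge5$ the order is $T^{-1/2}$. For $d=4$ the exponent exists and depends on the initial variance.
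\end{abstract}

\section{Introduction and main result}
\subsection{Introduction}
A real-valued process $X$ has persistence exponent $\theta$ if
$$
\P(X_t\ge0,\ 0\le t\le T)=T^{-\theta+o(1)},\qquad T\to\infty.
$$
For integrated random walks this probability is well understood. Sinai \cite{sinai} found the exponent $1/4$, Aurzada, Dereich and Lifshits \cite{adl} found $1/2$ for the bridge, and general steps are treated in \cite{ddg,dw}. Surveys of the subject are \cite{as,bms}.

An integrated walk is a linear function of independent variables. In physics the question is mainly asked for interacting systems: which fraction of space has stayed in one phase up to time $T$? The best known exact answer, the exponent $3/8$ of the Ising chain \cite{dhp}, rests on a Pfaffian structure special to one dimension, see \cite{ftz}. Here we treat the reaction $A+B\to\emptyset$ in every dimension. Majumdar, Sire, Bray and Cornell \cite{msbc} predicted in 1996 that for $d<4$ the fraction of space not yet swept by the fronts between the two species decays with the persistence exponent of the heat equation.

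The model is as follows. Each particle jumps to each neighbouring site of $\Z^d$ at rate one. When it lands on a site holding particles of the other type, it disappears together with one of them. Let $\eta_t(x)$ be the number of $A$-particles minus the number of $B$-particles at $x$. We assume that the $\eta_0(x)$ are i.i.d.\ integers with
$$
\E\eta_0(0)=0,\qquad \sigma^2:=\E\eta_0(0)^2>0,\qquad \E e^{c|\eta_0(0)|}<\infty\ \text{ for some }c>0.
$$
This covers symmetric Bernoulli signs and Poisson clouds of equal density. We study the event that no $B$-particle visits the origin,
$$
\Omega_T^+:=\{\eta_t(0)\ge0,\ 0\le t\le T\}.
$$
Let $Z$ be the centered stationary Gaussian process with correlation $K(s)=\cosh(s/2)^{-d/2}$, and put
$$
Q(L):=\P(Z(s)\ge0,\ 0\le s\le L),\qquad \theta_d:=-\lim_{L\to\infty}L^{-1}\log Q(L).
$$
The number $\theta_d\in(0,\infty)$ is the persistence exponent of the heat equation started from white noise \cite{msbc,dhz,dm}. We write $\approx$ when the ratio of two quantities stays between positive constants.

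\begin{thm}\label{thm:main} Let $T\to\infty$.
\begin{itemize}
\item[(a)] If $d\le3$, then $\P(\Omega_T^+)\approx T^{-\theta_d}$. In particular,
$$\P(\Omega_T^+)\approx T^{-3/16}\qquad\text{for }d=2.$$
\item[(b)] If $d=4$, then $\P(\Omega_T^+)=T^{-\vartheta(\sigma)+o(1)}$, where $\vartheta(\sigma)\in(0,\infty)$ is given by $(\ref{eq:vartheta})$. One has $\vartheta(\sigma)\to1/2$ as $\sigma\to0$, and $\limsup_{\sigma\to\infty}\vartheta(\sigma)\le3/8$.
\item[(c)] If $d\ge5$, then $\P(\Omega_T^+)\approx T^{-1/2}$.
\end{itemize}
\end{thm}

Some comments are in order. The value $\theta_2=3/16$ is due to Poplavskyi and Schehr \cite{ps} and to FitzGerald, Tribe and Zaboronski \cite{ftz}. The latter prove that the power series with independent standard Gaussian coefficients has no zero in $[-1+2\eps,1-2\eps]$ with probability $\sim c\,\eps^{3/8}$. After normalization and the substitution $x=\tanh(s/2)$ this series is $Z$. The same exponent governs random polynomials without real zeros \cite{dpsz}, and $Z$ is also the limit of repeatedly integrated Brownian motion in logarithmic time \cite{msbc,ad}. What is new in (a) is the passage to the particle system. We know of no earlier interacting particle system in dimension above one for which a persistence exponent that is not of mean-field type has been determined exactly. No closed form is known for $\theta_1$ and $\theta_3$; simulations give $0.1207$ and $0.238$ \cite{msbc}.

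Exchanging the types shows that the theorem also holds for the event that the origin sees only one species. This is our lattice reading of ``not swept by a front''. O'Donoghue and Bray \cite{ob} considered instead the sites at which no reaction has occurred, and found numerical evidence for the exponent $\theta_1$ at high density. Part (a) holds at every density.

The closest rigorous work is that of Bramson and Lebowitz. They proved that the density has order $t^{-\min(d/4,1)}$ \cite{bl1}, and that for $d\le3$ the local density of the minority type is of smaller order \cite{bl2}. For persistence we need that there is no minority particle at all, with an error smaller than any power of $t$. The argument for $d\ge4$ builds on the modified rate equations of van den Berg and Kesten \cite{vdbk}. See \cite{cardy,tz} for persistence in one-type reactions.

Section~\ref{sec:density} contains estimates for the density, and Section~\ref{sec:seg} proves the segregation of the types for $d\le3$. Section~\ref{sec:gauss} deals with the Gaussian process, and Section~\ref{sec:rate} with the rate equation for $d\ge4$. The theorem is proved in Section~\ref{sec:proof}.

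\subsection{Overview of the proof and notation}
Let $g_t$ and $H_t$ be the transition function and the semigroup of one walk, and let $u_t:=H_t\eta_0$. Annihilation conserves charge, so $u_t=\E(\eta_t\,|\,\eta_0)$.

For $d\le3$ we show that $u_t(0)$ decides which type is present at the origin, unless it is below its natural size $t^{-d/4}$ by a small power of $t$. In logarithmic time this turns $\Omega_T^+$ into a persistence event for $Z$ with an exponentially decaying barrier. Such a barrier changes $Q(L)$ only by a constant factor. The comparison may fail at early times, and we separate these failures from the later scales.

For $d\ge4$ both types are present everywhere. The density $\beta$ of the $B$-particles follows a rate equation, and they arrive at the origin at rate $\gamma\beta(t,0)$, where
$$\gamma:=\Big(\int_0^\infty g_t(0)\,dt\Big)^{-1}.$$
For $d\ge5$ one has $\beta=1/(2\gamma t)$. For $d=4$ the function $\beta$ stays random.

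For functions on $\Z^d$ we write $\ip fw=\sum_xf(x)w(x)$, $|f|_1,|f|_2,|f|_\infty$ for the usual norms, and $|\nabla f|^2(x)=\sum_{y\sim x}(f(y)-f(x))^2$. For random variables, $\|\cdot\|_p$ is the $L^p$ norm, $p\ge2$. Constants $c,C$ may depend on $d$, on $p$ and on the initial law. A quantity is \emph{negligible} if it is $O(t^{-N})$ for every $N$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We put $\rho(t):=\E\eta_t^+(0)=\E\eta_t^-(0)$. Finally, $(\cF_t)$ is any filtration for which $\eta$ is Markov with the above rates.

\section{The density of the particles}\label{sec:density}
\subsection{Some auxiliary lemmas}
Give every particle alive at time $s$ an independent walk, its \emph{ghost}, which goes on after the particle has been annihilated. The infinite system is a limit of finite ones, see \cite{bl1,crs}. The identities below pass to this limit because the particles are dominated by their ghosts.

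We use three properties of ghosts. First, Rosenthal's inequality and translation invariance give, for $f\ge0$,
\begin{equation}\label{eq:ghost}
\big\|\ip f{|\eta_{s+v}|}\big\|_p\le C\big(|f|_1\,\|H_v|\eta_s|(0)\|_p+|f|_\infty\big).
\end{equation}
In particular $\sup_t\|\eta_t(0)\|_p<\infty$. Second, given $\cF_s$, the expected number of $n$-tuples of distinct particles sitting at $x_1,\dots,x_n$ at time $s+v$ is at most
\begin{equation}\label{eq:npoint}
\textstyle\prod_{i\le n}H_v|\eta_s|(x_i).
\end{equation}
Third, for a fixed path $Y$ with $J$ jumps in $[0,v]$,
\begin{equation}\label{eq:range}
\sum_x\P(\text{a walk from $x$ meets $Y$ during }[0,v])\le1+J+2dv.
\end{equation}
Indeed, the sum is the expected size of the range of $Y-X$, where $X$ is a walk from $0$.

We also use the Burkholder--Rosenthal inequality. A martingale $X$ with $X_0=0$, predictable bracket $\langle X\rangle$ and jumps bounded by $J$ satisfies
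\begin{equation}\label{eq:BR}
\|X_s\|_p\le C\big(\|\langle X\rangle_s\|_{p/2}^{1/2}+J\big).
\end{equation}
For example, $v\mapsto\ip{H_{s-v}f}{\eta_v}$ is a martingale. Its increment over $[0,s]$ is $\ip f{\eta_s-u_s}$, and its bracket is
\begin{equation}\label{eq:bracket}
\int_0^s\ip{|\nabla H_{s-v}f|^2}{|\eta_v|}\,dv.
\end{equation}
Note that $\int_0^\infty\sum_x|\nabla H_vf|^2(x)\,dv=|f|_2^2$.

\begin{lem}\label{lem:couple}
Two systems $\eta,\eta'$ can be coupled so that $\eta'-\eta$ is again a two-type annihilating system. In particular, $\eta_0'\ge\eta_0$ implies $\eta'_t\ge\eta_t$ for all $t$, and a single unit of difference performs a random walk.
\end{lem}
\begin{proof}
At each site pair as many particles of $\eta$ as possible with particles of the same type in $\eta'$, and let pairs jump together. This leaves $|\eta'(x)-\eta(x)|$ unpaired particles at $x$. A jump of a pair does not change $\eta'-\eta$, and a jump of an unpaired particle moves one unit of it.
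\end{proof}

\begin{lem}\label{lem:conc}
For $s\ge0$ and $\delta\ge1$,
$$
\big\|H_\delta|\eta_s|(0)-2\rho(s)\big\|_p\le C\delta^{-d/4}\Big(1+\int_0^s\rho(v)\,dv\Big)^{1/2}+Cs\,\delta^{-d/2}.
$$
\end{lem}
\begin{proof}
Let $\phi<\infty$ be the supremum of the left-hand side over times up to $s$. Put $F_v(\eta_v):=\E(H_\delta|\eta_s|(0)\,|\,\cF_v)$. By Lemma~\ref{lem:couple}, changing $\eta_v(x)$ by one changes $F_v$ by at most $g_{\delta+s-v}(x)\le C\delta^{-d/2}$. Burkholder's inequality for the independent initial values gives
$$\|F_0(\eta_0)-2\rho(s)\|_p\le C|g_{\delta+s}|_2\le C\delta^{-d/4}.$$
The martingale $F_v(\eta_v)$ has bracket at most $C\delta^{-d/2}\int_0^s\sum_{|x|\le1}H_{\delta+s-v}|\eta_v|(x)\,dv$, and the integrand has norm at most $C(\rho(v)+\phi)$. Hence $\phi\le C\delta^{-d/4}(1+\int_0^s\rho+s\phi)^{1/2}$ by (\ref{eq:BR}), which implies the claim.
\end{proof}

\subsection{Decay of the density}
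Let $r$ be a large integer, $R\ge r\log r$ and $w(x):=\exp(-\sum_i|x_i|/R)$. Tile $\Z^d$ by cubes $D$ of side $r$. Let $m_D\le n_D$ be the numbers of particles of the two types in $D$ at time $s$, in increasing order. Put $\ell=\log r$ if $d=2$ and $\ell=1$ otherwise.

\begin{lem}\label{lem:step} One has
$$
\E\big(\ip w{\eta^-_{s+r^2}}\,\big|\,\cF_s\big)\le\ip{H_{r^2}w}{\eta_s^-}-\frac c\ell\sum_D(\max_Dw)\,m_D\min(1,n_Dr^{2-d}).
$$
\end{lem}
\begin{proof}
Run the ghosts for time $r^2$. Call a ghost tame if it makes at most $4dr^2$ jumps and ends within $r\log r$ of its start. This fails with probability negligible in $r$. Join two ghosts of opposite types from the same cube by an edge if both are tame and they meet in the second half of the time interval.

Let $\pi:=\min(1,r^{2-d})$. Two walks whose starting points differ by $x$, $|x|\le Cr$, meet in the second half with probability at least
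$$\int_{r^2/2}^{r^2}g_{2v}(x)\,dv\Big/\int_0^{r^2}g_{2v}(0)\,dv\ge c\pi/\ell.$$
By (\ref{eq:range}) and $g_{r^2/2}\le Cr^{-d}$, a walk meets a given tame path in the second half with probability at most $C\pi$. So, given that an edge is present, the expected number of edges adjacent to it is at most $Cn_D\pi$.

Order the edges at random and keep those that precede all adjacent edges. The kept edges are disjoint. By Jensen's inequality their expected number in $D$ is at least
$$
\frac{c\,m_Dn_D\pi/\ell}{1+Cn_D\pi}\ge\frac {c'}\ell\,m_D\min(1,n_Dr^{2-d}).
$$
At least one end of each kept edge has been annihilated, and its ghost ends at a point where $w\ge c\max_Dw$.

Finally, $\ip{H_{r^2}w}{\eta_s^-}$ exceeds the left-hand side of the claim by the expected final weight of the ghosts of the annihilated $B$-particles. Two particles that annihilate do so at the same site. By the strong Markov property this expected weight is therefore one half of that of all annihilated particles.
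\end{proof}

The next bounds are due to \cite{bl1} for Poisson data. The proof of the lower bound follows \cite{bl1,crs}.

\begin{prop}\label{prop:density}
Let $t\ge1$. Then $\rho(t)\le Ct^{-1/5}$ for $d\le3$, and $\rho(t)\approx1/t$ for $d\ge4$.
\end{prop}
\begin{proof}
By (\ref{eq:bracket}), $\E\ip{1_D}{\eta_s}^2\le Cr^d$, so $\E m_D\ge\rho(s)r^d-Cr^{d/2}$. Take $r=\lceil C_1\rho(s)^{-2/\min(d,4)}\rceil$ with $C_1$ large. Then $\E m_D\ge\rho(s)r^d/2\ge r^{d-2}$. The function $m\min(1,mr^{2-d})$ dominates the convex function $m^2/(m+r^{d-2})$. Taking expectations in Lemma~\ref{lem:step} we get $\rho(s+r^2)\le(1-c/\ell)\rho(s)$. The upper bounds follow by iteration.

For the lower bound, obtain $\eta_0'$ by resampling each $\eta_0(x)$ independently with a small probability, chosen so that $z:=\E|\eta_0'(0)-\eta_0(0)|=c/t$. Use Lemma~\ref{lem:couple}. By (\ref{eq:range}), a particle of $\eta'-\eta$ meets a ghost from another site before time $t$ with probability at most $z(1+4dt)\le1/2$. Hence $4\rho(t)\ge\E|\eta_t'(0)-\eta_t(0)|\ge z/2$.
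\end{proof}

\section{Segregation of the types for $d\le3$}\label{sec:seg}
In this section we show that the sign of $u$ determines which type is seen at the origin. Put $\eps:=10^{-3}$.

\begin{prop}\label{prop:seg}
Let $d\le3$ and $y:=t^{-d/4-\eps}$. The following holds w.o.p.\ for all $s\in[t,3t]$.
\begin{itemize}
\item[(i)] If $u_s(0)\ge y$, then $\eta_s(0)\ge0$.
\item[(ii)] If $u_s(0)\le-y$, then $\eta_v(0)<0$ for some $v\le s$.
\end{itemize}
\end{prop}
\begin{proof}
We use the cubes and the weight of Lemma~\ref{lem:step} with
$$r=\lfloor t^{1/2-5\eps}\rfloor,\qquad R=t^{1/2-4\eps},\qquad\text{and put}\quad R'=t^{1/2-3\eps},\quad J=\lceil t^\eps\rceil.$$

1.) At times of order $t$, the space differences and the time derivative of $u$ have norms $O(t^{-d/4-1/2})$ and $O(t^{-d/4-1})$. Hence w.o.p.
\begin{equation}\label{eq:flat}
|u_v(x)-u_s(0)|\le y/4\quad\text{for }v,s\in[t/2,3t],\ |v-s|\le t^{1-3\eps},\ |x|\le2R'.
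\end{equation}

2.) Next we claim that w.o.p., for all integers $v\in[t/2,3t]$ and all cubes $D$ within distance $R'$ of the origin,
\begin{equation}\label{eq:charge}
|\ip{1_D}{\eta_v-u_v}|\le yr^d/4.
\end{equation}
Consider the bracket (\ref{eq:bracket}) for $f=1_D$ and terminal time $v$. Times $z\le\sqrt t$ contribute at most $Cr^dt^{-1/2}$ to its norm, since $\sum_x|\nabla H_{v-z}1_D|^2\le Cr^d/t$. For $z\ge\sqrt t$ use (\ref{eq:ghost}) with $s=t^{1/8}$. Lemma~\ref{lem:conc} and Proposition~\ref{prop:density} give $\|H_{z-s}|\eta_s|(0)\|_p\le Ct^{-1/40}$, and $|\nabla H_{v-z}1_D|^2\le C/(1+v-z)$. So these times contribute at most $C(t^{-1/40}r^d+\log t)$.

By (\ref{eq:BR}), the left-hand side of (\ref{eq:charge}) has norm at most $Ct^{-1/80}r^{d/2}$. The right-hand side is at least $t^{-9\eps}r^{d/2}$ for large $t$, and $9\eps<1/80$. As $p$ is arbitrary, the claim follows.

3.) Fix an integer $v\in[3t/4,3t]$. Let $G_v\in\cF_0$ be the event that $u_z(x)\ge3y/4$ for $z\in[v-Jr^2,v]$ and $|x|\le2R'$. Suppose that $G_v$ occurs and that (\ref{eq:charge}) holds at an integer time $z$ in this interval. Then in each cube within distance $R'$ the $A$-particles outnumber the $B$-particles by at least $yr^d/2$. This exceeds $r^{d-2}$, because $d\le3$.

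Put $V_z:=\ip w{\eta_z^-}$. Since $\Delta w\le CR^{-2}w$, Lemma~\ref{lem:step} gives on this event
$$
\E(V_{z+r^2}\,|\,\cF_z)\le\big(e^{Cr^2/R^2}-c/\ell\big)V_z+C\sum_{|x|>R'}w(x)\eta_z^-(x).
$$
The last sum has negligible expectation. By the Cauchy--Schwarz inequality, failure of (\ref{eq:charge}) also contributes a negligible amount. Thus
$$\E(V_{z+r^2};G_v)\le(1-c/\log t)\,\E(V_z;G_v)+\text{negligible}.$$
After $J$ steps, $\E(V_v;G_v)$ is negligible. A walk from $x$ visits the ball $\{|\cdot|\le R\}$ within time one with probability at most $Cw(x)$. Hence w.o.p., for every such $v$, on $G_v$ there is no $B$-particle in this ball during $[v,v+1]$. Together with (\ref{eq:flat}) this proves (i).

4.) Let $u_s(0)\le-y$ and $v=\lfloor s\rfloor-r^2$. By step 3 with the types exchanged, the ball contains no $A$-particle during $[v,v+r^2]$. By (\ref{eq:flat}) and (\ref{eq:charge}), the cube containing the origin holds at least $yr^d/2$ $B$-particles at time $v$.

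Each of their ghosts independently reaches the origin within time $r^2$, without leaving the ball, with probability at least $c\min(1,r^{2-d})/\ell$. Moreover $yr^{\min(d,2)}\ge t^{1/5}$. So w.o.p., for every integer $v\le3t$ at which the cube holds that many $B$-particles, some ghost succeeds. Its particle cannot have been annihilated on the way, which proves (ii).
\end{proof}

\section{The Gaussian process}\label{sec:gauss}
\subsection{Decaying barriers}
Put $\alpha:=\eps/2$ and $\theta:=\theta_d$. Cameron--Martin shifts were used in \cite{ad} to change a barrier without changing the exponent. We need control of the constant as well.

\begin{lem}\label{lem:barrier}
There is $C$ such that for all $L,\lambda,\mu\ge0$,
\begin{align*}
\P\big(Z(s)\ge-\lambda e^{-\alpha s}-\mu e^{-\alpha(L-s)},\ 0\le s\le L\big)&\le e^{C(\lambda+\mu)}Q(L),\\
\P\big(Z(s)\ge\lambda e^{-\alpha s},\ 0\le s\le L\big)&\ge e^{-C(\lambda+\lambda^2)}Q(L).
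\end{align*}
\end{lem}
\begin{proof}
Let $\xi:=\int_0^\infty e^{-\alpha v}Z(v)\,dv$ and $f(s):=\E\xi Z(s)$. Since $\alpha<d/4$, we have $f(s)\approx e^{-\alpha s}$ for $s\ge0$. Put
$$\psi_L(\lambda,\mu):=\log\P\big(Z(s)+\lambda f(s)+\mu f(L-s)\ge0,\ 0\le s\le L\big),$$
and $\psi_L(\lambda):=\psi_L(\lambda,0)$. The function $\psi_L$ is concave on $\R^2$, because Gaussian measures are log-concave. By the Cameron--Martin formula it is smooth, and
$$\psi_L(\lambda)+\tfrac12\lambda^2\E\xi^2=\log\E\big(e^{\lambda\xi};\,Z\ge0\text{ on }[0,L]\big)$$
is convex.

Choose $L_0$ with $2f(s+L_0)\le f(s)$ for all $s\ge0$. Then
$$Q(L_0)\,e^{\psi_L(2)}\le e^{\psi_{L+L_0}(2)}\le e^{\psi_L(1)}.$$
The first inequality is Slepian's. For the second, drop the constraint on $[0,L_0)$ and shift time. Concavity now gives $\psi_L'(2)\le-\log Q(L_0)$, and convexity gives $\psi_L'(0)\le\psi_L'(2)+2\E\xi^2\le C$.

By time reversal the two partial derivatives of $\psi_L$ at the origin agree. The first claim follows from the tangent plane of the concave function. The second follows from the tangent line of the convex one.
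\end{proof}

\begin{prop}\label{prop:Q} One has $Q(L)\approx e^{-\theta L}$ for $L\ge0$.
\end{prop}
\begin{proof}
By Slepian's inequality $Q$ is supermultiplicative, so $Q(L)\le e^{-\theta L}$. For the converse let $L\ge1$, and choose $b$ with $K(s)\le b^2e^{-\alpha|s|}$. Take independent copies $Z_i$ of $Z$ and independent standard normal variables $\xi_{ij},\xi_j$. On the block $[iL,(i+1)L]$, $0\le i<n$, define
$$X(s)=Z(s)+b\sum_{j=0}^n\xi_{ij}e^{-\alpha|s-jL|},\qquad Y(s)=Z_i(s)+b\sum_{j=0}^n\xi_je^{-\alpha|s-jL|}.$$
The covariances agree within a block, and between blocks those of $Y$ are larger. Hence $\P(X\ge0)\le\P(Y\ge0)$.

On each block the added term has the form $\lambda_ie^{-\alpha(s-iL)}+\mu_ie^{-\alpha((i+1)L-s)}$. For $X$ these $2n$ coefficients are independent and centered, so $\P(X\ge0)\ge4^{-n}Q(nL)$. For $Y$ we have $\sum_i(|\lambda_i|+|\mu_i|)\le C\sum_j|\xi_j|$. Conditioning on the $\xi_j$ and using Lemma~\ref{lem:barrier} gives $\P(Y\ge0)\le(CQ(L))^n$. Take $n$-th roots and let $n\to\infty$.
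\end{proof}

\subsection{Coupling with white noise}
Let $W$ be white noise on $\R^d$, let $\bar g_t(x)=(4\pi t)^{-d/2}e^{-|x|^2/4t}$, and put $U_t(x):=\int\bar g_t(y-x)W(dy)$. We realize $Z$ as $Z(s)=(8\pi e^s)^{d/4}U_{e^s}(0)$. Let $\Lambda_j:=[-4^j,4^j)^d$, and let $\cG_j$ be generated by the restrictions of $\eta_0$ and $W$ to $\Lambda_j$.

\begin{lem}\label{lem:kmt}
One can couple $\eta_0$ and $W$ so that each $\cG_j$ is independent of $W$ outside $\Lambda_j$, and for $t\ge1$
$$\|u_t(x)-\sigma U_t(x)\|_p\le Ct^{-d/4}\big(t^{-1/16}+(|x|/t)^{1/2}\big).$$
\end{lem}
\begin{proof}
Tile $\Lambda_0$ by unit cubes and $\Lambda_{j+1}\setminus\Lambda_j$ by cubes of side $2^j$. The cube containing $y$ has side $\approx(1+|y|)^{1/2}$. By \cite{kmt}, a sum of $n$ of our variables can be coupled with a centered Gaussian variable of the same variance so that the difference exceeds $C\log n+z$ with probability at most $Ce^{-cz}$. Couple $\ip{1_D}{\eta_0}$ and $\sigma W(D)$ in this way, independently for the different cubes $D$.

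Let $\hat g$ be obtained by averaging $\bar g_t(\cdot-x)$ over each cube. The Poincar\'e inequality and the local limit theorem show that replacing both kernels by $\hat g$ causes an error with squared norm at most
$$Ct^{-d/2-1}+C\int(1+|y|)\,|\nabla\bar g_t(y-x)|^2dy\le Ct^{-d/2-1}(\sqrt t+|x|).$$
What remains is a sum of independent centered terms. Its squared norm is at most
$$C\sum_D(\hat g|_D)^2\log^2(1+|D|)\le C\int(1+|y|)^{-1/4}\bar g_t(y-x)^2dy\le Ct^{-d/2-1/8}.$$
This proves the lemma.
\end{proof}

From now on $W$ is coupled in this way and is $\cF_0$-measurable.

\begin{lem}\label{lem:decouple}
For $j\ge1$, $\cB\in\cG_j$ and $L\ge0$,
$$\P\big(\cB\cap\{Z(s)\ge-4e^{-\alpha s},\ j\le s\le L\}\big)\le C\,\P(\cB)^{1/2}e^{3\theta j-\theta L}.$$
\end{lem}
\begin{proof}
This is trivial for $L\le3j$. Otherwise write $Z=Z^{\rm in}+Z^{\rm out}$, according to the noise inside and outside $\Lambda_j$. The variances of $Z^{\rm in}(s)$ and of its derivative are at most $C4^{jd}e^{-ds/2}\le Ce^{-d(s-3j)/2}$. Hence $Y:=\sup_{s\ge3j}e^{\alpha(s-3j)}|Z^{\rm in}(s)|$ has Gaussian tails, uniformly in $j$.

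On our event, $Z^{\rm out}(s)\ge-(4+Y)e^{-\alpha(s-3j)}$ on $[3j,L]$. Adding an independent copy of $Z^{\rm in}$ to $Z^{\rm out}$ gives a copy of $Z$ independent of $\cG_j$. With probability at least $1/2$ the added term is bounded by $Ce^{-\alpha(s-3j)}$. So by Lemma~\ref{lem:barrier} the probability of our event given $\cG_j$ is at most $1_\cB\,Ce^{CY}Q(L-3j)$. Now use the Cauchy--Schwarz inequality.
\end{proof}

\section{The rate equation for $d\ge4$}\label{sec:rate}
\subsection{The limiting equation}\label{sec:pde}
For $d\ge5$ put $\tilde U:=0$ and $\beta(t,x):=1/(2\gamma t)$. For $d=4$ put $\tilde U:=\sigma U$, and let $\beta$ be the largest nonnegative solution of
\begin{equation}\label{eq:pde}
\partial_t\beta=\Delta\beta-2\gamma\beta(\beta+\tilde U)\qquad\text{on }(0,\infty)\times\R^4.
\end{equation}
To construct it, solve the equation in $(1/n,n]\times\{|x|<n\}$ with the value $k$ on the parabolic boundary, and let $k\uparrow\infty$ and then $n\uparrow\infty$. Both limits are monotone by the comparison principle. They are finite, because in a cylinder $(t_0,t_0+r^2]\times\{|x-x_0|<r\}$ the Keller--Osserman barrier
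\begin{equation}\label{eq:KO}
\sup\tilde U^-+\frac C{t-t_0}+\frac{Cr^2}{(r^2-|x-x_0|^2)^2}
\end{equation}
is a supersolution, with $C$ independent of $\sigma$.

The solution $\beta$ is a decreasing function of $U$. Its law is invariant under translations in space and under $\beta\mapsto\lambda\beta(\lambda t,\sqrt\lambda x)$. By (\ref{eq:KO}), interior parabolic estimates and scaling, the norms of $\beta$, $\nabla\beta$ and $\partial_t\beta$ are $O(t^{-1})$, $O(t^{-3/2})$ and $O(t^{-2})$.

In all dimensions $d\ge4$, the function $M:=2\beta+\tilde U$ satisfies
\begin{equation}\label{eq:M}
\partial_tM=\Delta M-\gamma(M^2-\tilde U^2),\qquad M\ge1/(\gamma t).
\end{equation}
For $d=4$ the inequality follows by comparison in the approximating cylinders.

Now let $d=4$ and $\Phi(L):=\E\exp(-\gamma\int_1^{e^L}\beta(t,0)\,dt)$. Increasing functions of a Gaussian field with nonnegative covariances are positively correlated \cite{pitt}. With scaling this shows that $\Phi$ is supermultiplicative, so we may define
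\begin{equation}\label{eq:vartheta}
\vartheta(\sigma):=\lim_{L\to\infty}\frac{-\log\Phi(L)}L=\inf_{L>0}\frac{-\log\Phi(L)}L.
\end{equation}

\begin{lem}\label{lem:vartheta}
One has $\vartheta(\sigma)>0$, $\ |\vartheta(\sigma)-\frac12|\le\gamma^2\sigma^2/(128\pi^2)$, and $\limsup_{\sigma\to\infty}\vartheta(\sigma)\le\theta_4\le3/8$.
\end{lem}
\begin{proof}
Put $z:=\gamma^2\E\tilde U_1(0)^2=\gamma^2\sigma^2/(8\pi)^2$. For $0<\lambda\le1$, (\ref{eq:M}) gives $\gamma\beta\ge\lambda\gamma\beta\ge\frac\lambda2(1/t-\gamma\tilde U)$. Since $\int K=4$, the variance of $\gamma\int_1^{e^L}\tilde U_t(0)\,dt$ is at most $4zL$. Hence $\vartheta\ge\lambda/2-\lambda^2z/2$.

By scaling, $\gamma\E M(t,0)=A/t$ for some $A\ge1$. Taking expectations in (\ref{eq:M}) gives $A\ge A^2-z$, so $A\le1+z$. By Jensen's inequality $\vartheta\le\gamma\E\beta(1,0)=A/2$. This proves the first two claims.

In a cylinder on which $U\ge c>0$, the barrier bounds $\beta$ locally, uniformly in $\sigma$, and $\partial_t\beta\le\Delta\beta-2\gamma c\sigma\beta$. So $\beta\to0$ locally uniformly on $\{U>0\}$ as $\sigma\to\infty$. Thus $\liminf_\sigma\Phi(L)\ge\P(Z>0\text{ on }[0,L])$, which equals $Q(L)$ by Lemma~\ref{lem:barrier}. By (\ref{eq:vartheta}), $\limsup\vartheta\le\theta_4$. Finally $\cosh(s/2)^{-2}\ge1/\cosh s$, so Slepian's inequality gives $\theta_4\le2\theta_2=3/8$.
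\end{proof}

\subsection{One time step}
We write $X\prec y$, or $X=O_\prec(y)$, if $\|X\|_p\le C_{p,\tau}t^\tau y$ for all $p$ and all $\tau>0$, uniformly in the other variables. Put
$$\delta=\delta(t):=t^{9/10},\qquad h=h(t):=t^{19/20},\qquad t^*:=t-\delta(t),\qquad c_0:=1/100.$$
The smoothed densities are $a_t:=H_{\delta(t)}\eta^+_{t^*}$, $b_t:=H_{\delta(t)}\eta^-_{t^*}$ and $m_t:=a_t+b_t$.

From (\ref{eq:ghost}) started at time $v/2$, Lemma~\ref{lem:conc} and Proposition~\ref{prop:density} we get, for $f\ge0$,
\begin{equation}\label{eq:apriori}
\big\|\ip f{|\eta_v|}\big\|_p\le C\Big(|f|_1\frac{\log(2+v)}{1+v}+|f|_\infty\Big).
\end{equation}
In particular $m_t\prec1/t$. With (\ref{eq:npoint}) it shows that for $v\approx t$
\begin{equation}\label{eq:intens}
\text{the $n$-point intensities at time $v$, given $\cF_{v-\sqrt t}$, are }\prec t^{-n}.
\end{equation}
With (\ref{eq:BR}) and (\ref{eq:bracket}) it gives
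\begin{equation}\label{eq:ab}
a_t-b_t-u_t\prec(t^{-1}\delta^{-2})^{1/2}=t^{-7/5}.
\end{equation}

\begin{lem}\label{lem:scheme}
One has $m_{t+h}=H_h\big[m_t-\gamma h(m_t^2-u_t^2)\big]+O_\prec(ht^{-2-c_0})$.
\end{lem}
\begin{proof}
All times below are $\approx t$. We use the following averaging principle. Let $Y$ be adapted. Suppose that its integral over any interval of length at most $\ell$ is $\prec y$, and that $\E(Y_v\,|\,\cF_{v-\ell})\prec y'$. Then for $|I|\ge\ell$
\begin{equation}\label{eq:av}
\int_IY_v\,dv\prec y\sqrt{|I|/\ell}+|I|\,y'.
\end{equation}
To see this, cut $I$ into blocks of length $\ell$ and apply Burkholder's inequality to the even and the odd blocks separately.

1.) The rate of annihilation at $x$ is
$$\lambda_v(x):=\sum_{y\sim x}|\eta_v(y)|\,1_{\{\eta_v(x)\eta_v(y)<0\}}\le|\eta_v(x)|\sum_{y\sim x}|\eta_v(y)|.$$
Let $w$ be a probability weight with $|w|_\infty\le C\delta^{-2}$. Moments of occupation numbers are positive combinations of factorial moments. So, by (\ref{eq:npoint}), (\ref{eq:apriori}) and H\"older's inequality, a given moment of $\ip w{\lambda_v}$ can be bounded by replacing $|\eta_v|$ on the right with independent Poisson variables of mean $Ct^{-1}\log t$. The summands then have finite range of dependence, and Rosenthal's inequality gives $\ip w{\lambda_v}\prec\delta^{-2}$.

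By (\ref{eq:intens}), the mean of $\ip w{\lambda_v}$ given $\cF_{v-\sqrt t}$ is $\prec t^{-2}$. Use (\ref{eq:av}) with $\ell=\sqrt t$, and note that $t^{1/4}\delta^{-3/2}=\delta t^{-2}$. For any such weights $w_v$ this gives
\begin{equation}\label{eq:crude}
\int_I\ip{w_v}{\lambda_v}\,dv\prec(|I|+\delta)\,t^{-2}.
\end{equation}

2.) The drift of $|\eta_v|$ is $\Delta|\eta_v|-2\lambda_v$. Hence for $s\le s'$
\begin{equation}\label{eq:duhamel}
m_{s'}=H_{s'-s}m_s-2\int_{s^*}^{s'^*}H_{s'-v}\lambda_v\,dv+O_\prec(t^{-7/5}).
\end{equation}
Indeed, at the origin the martingale term has bracket at most $C\int(\ip{|\nabla g_{s'-v}|^2}{|\eta_v|}+\ip{g_{s'-v}^2}{\lambda_v})\,dv$. This is $\prec t^{-1}\delta^{-2}$ by (\ref{eq:apriori}) and (\ref{eq:crude}).

Take $s=t-t^{49/50}$. For $|v-t|\le h$ we obtain $m_v=H_{v-s}m_s+O_\prec(t^{-1-1/50})$. The smoothness of the heat kernel then gives
\begin{equation}\label{eq:smooth}
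m_v(y)-m_t(x)\prec t^{-1-c_0}\big(1+|x-y|/\sqrt h\big).
\end{equation}
The same bound holds for $u$.

3.) We claim that
\begin{equation}\label{eq:rate}
\E\big(\lambda_v(x)-2\gamma a_v(x)b_v(x)\,\big|\,\cF_{v-2\delta(v)}\big)\prec t^{-2-1/10}.
\end{equation}
Start ghosts at time $v^*$. Let $\cN$ count the pairs of opposite type that do not meet during $[v^*,v]$, and that sit at $x$ and at a neighbour of $x$ at time $v$. Then $\cN-\lambda_v(x)$ is nonnegative, and it is at most the number of these pairs that are met by a third ghost. By (\ref{eq:range}) and (\ref{eq:intens}), this number has conditional mean $\prec\delta t^{-3}$.

To compute $\E(\cN\,|\,\cF_{v^*})$, reverse time. Two walks from $x$ and from a neighbour never meet with probability $\gamma/(2d)$. They meet after time $\delta^{1/3}$ with probability $O(\delta^{-1/3})$, and at that time their mean distance from $x$ is $O(\delta^{1/6})$. So their law at time $\delta(v)$, restricted to the event of no meeting, is within total variation $O(\delta^{-1/3})$ of
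$$\tfrac\gamma{2d}\,g_{\delta(v)}(\cdot-x)\otimes g_{\delta(v)}(\cdot-x).$$
Summing over the neighbours and the two assignments of types gives $2\gamma a_v(x)b_v(x)$. By (\ref{eq:intens}) the error has conditional mean $\prec\delta^{-1/3}t^{-2}$. This proves (\ref{eq:rate}).

4.) Use (\ref{eq:duhamel}) with $s=t$ and $s'=t+h$. By (\ref{eq:crude}), (\ref{eq:rate}) and (\ref{eq:av}) with $\ell=4\delta$, we may replace $\lambda_v$ by $2\gamma a_vb_v$ at the cost $O_\prec(ht^{-2-1/40})$. By (\ref{eq:ab}), $4a_vb_v=m_v^2-u_v^2+O_\prec(t^{-12/5})$. The lemma now follows from (\ref{eq:smooth}).
\end{proof}

\subsection{Convergence of the density}
Fix a large $t_0$. Put $t_{n+1}:=t_n+h_n$, where $h_n:=h(t_n)$.

\begin{prop}\label{prop:b}
For $t=t_n$ one has $b_t(x)-\beta(t,x)\prec t^{-1-c_0}(1+|x|/\sqrt t)$.
\end{prop}
\begin{proof}
Write $m_j$ for $m_{t_j}$ and put $y_j:=1/(\gamma t_j)$. Let $k$ be the first index with $t_k\ge\sqrt t$. The first two steps show that $m_n(x)\ge y_n/2$ w.o.p.

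1.) The function $m-\gamma h_jm^2$ increases on $[0,1/(2\gamma h_j)]$, and $m_j(x)$ lies in this interval w.o.p. So Lemma~\ref{lem:scheme} gives, for any $0\le z\le y_j$,
\begin{equation}\label{eq:sub}
m_{j+1}\ge(1-\gamma h_jz)\,H_{h_j}(m_j\wedge z)-R_j,\qquad 0\le R_j\prec h_jt_j^{-2-c_0}.
\end{equation}
Take $z=y_j$. Since $(1-h_j/t_j)y_j\le y_{j+1}$, the left-hand side may then be replaced by $m_{j+1}\wedge y_{j+1}$. Iteration gives
$$m_n\ge c\,\frac{t_k}t\,H_{t-t_k}(m_k\wedge y_k)-O_\prec(t^{-1}t_k^{-c_0}).$$
For any $\tau>0$ we have $m_k\wedge y_k\ge t^{-\tau}m_k$, up to an error of negligible norm. By Lemma~\ref{lem:conc} and Proposition~\ref{prop:density}, $H_{t-t_k}m_k(x)\ge c/t_k$ w.o.p. Hence $m_n(x)\ge t^{-1-\tau}$ w.o.p., for every $\tau>0$.

2.) Put $z_j:=\frac23(t_j/t)^{c_0/2}y_j$ for $k\le j\le n$. By step 1 applied at time $t_k$, the expectation $\E(z_k-m_k(x))^+$ is negligible. For large $t$,
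$$(1-\gamma h_jz_j)z_j-z_{j+1}\ge\frac{h_jz_j}{5t_j}\ge c\,h_jt_j^{-2-c_0/2},$$
and this exceeds $R_j(x)$ w.o.p. By (\ref{eq:sub}) with $z=z_j$, the expectation $\E(z_j-m_j(x))^+$ grows by a negligible amount in each step. So it is negligible for $j=n$, and $m_n(x)\ge y_n/2$ w.o.p.

3.) The restriction of $(M,\tilde U)$ to $\Z^d$ satisfies the relation of Lemma~\ref{lem:scheme}. This follows from Duhamel's formula for (\ref{eq:M}), the bounds of Section~\ref{sec:pde} and the local limit theorem. Moreover,
$$u_t(x)-\tilde U_t(x)\prec t^{-1}\big(t^{-1/16}+(|x|/t)^{1/2}\big),$$
by Lemma~\ref{lem:kmt} if $d=4$, and because $u_t\prec t^{-5/4}$ if $d\ge5$.

Let $e_j:=m_j-M(t_j,\cdot)$ and subtract the two relations. Then $e_j$ is multiplied by $1-\gamma h_j(m_j+M)$. By step 2 and (\ref{eq:M}), this factor lies in $[0,1-3h_j/(2t_j)]$ w.o.p. Hence
$$|e_{j+1}|(x)\le(t_j/t_{j+1})^{3/2}H_{h_j}|e_j|(x)+O_\prec\Big(h_jt_j^{-2}\big(t_j^{-c_0}+(|x|/t_j)^{1/2}\big)\Big).$$
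Iterating from $j=0$ gives $e_n(x)\prec t^{-1-c_0}+t^{-3/2}(|x|+\sqrt t)^{1/2}$. Together with (\ref{eq:ab}) this proves the claim.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
\subsection{Proof of the upper bound for $d\le3$}
It suffices to treat $T=e^L$ with integer $L$. Here a sequence indexed by $k$ is called negligible if it is negligible in $t=e^k$. Put
\begin{gather*}
\pi_k:=\P\big(\eta_v(0)<0\text{ for some }v\in[e^k,e^{k+1}]\,\big|\,\eta_0\big),\\
\pi_k':=\P\big(\Omega^+_{e^{k+1}}\,\big|\,\eta_0\big),\qquad\zeta_k:=\min_{[k,k+1]}Z.
\end{gather*}
By Lemma~\ref{lem:kmt} at integer times and the bounds on time derivatives, w.o.p.\ $|u_v(0)-\sigma U_v(0)|\le t^{-d/4-1/20}$ on $[t,3t]$. Since $\alpha<\eps$, Proposition~\ref{prop:seg} shows that
\begin{equation}\label{eq:dich}
\E(\pi_k;\,\zeta_k\ge e^{-\alpha k})\quad\text{and}\quad\E(\pi_k';\,\zeta_k\le-e^{-\alpha k})\quad\text{are negligible.}
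\end{equation}

To apply Lemma~\ref{lem:decouple} we must localize the exceptional events. For $X\in\{\pi_k,\pi_k',\zeta_k\}$ and $j\ge k$, let $X^{(j)}$ be the value of $X$ when $\eta_0$ and $W$ are set to zero outside $\Lambda_j$. Then $\E|X-X^{(j)}|$ is negligible in $j$, uniformly in $k\le j$. For $\zeta_k$ this follows from the decay of $\bar g$. For $\pi_k$ and $\pi_k'$ it follows from Lemma~\ref{lem:couple}: the two systems agree at the origin unless a ghost from outside $\Lambda_j$ gets there by time $e^{j+1}$.

By Markov's inequality and (\ref{eq:dich}), there is a negligible sequence $\omega_j$ such that the union $\cB_j\in\cG_{j+1}$ of the following events has negligible probability:
\begin{itemize}
\item $|X^{(j+1)}-X^{(j)}|>\omega_j$ for some $k\le j$ and some $X\in\{\pi_k,\pi_k',\zeta_k\}$;
\item $\pi_j^{(j)}>\omega_j$ and $\zeta_j^{(j)}\ge2e^{-\alpha j}$;
\item $(\pi_j')^{(j)}>\omega_j$ and $\zeta_j^{(j)}\le-2e^{-\alpha j}$.
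\end{itemize}
Let $\bar\omega_k:=2\sum_{j\ge k}\omega_j$, and choose $k_0\ge1$ with $\bar\omega_k\le e^{-\alpha k}$ for $k\ge k_0$. If $k\ge k_0$ and no $\cB_j$ with $j\ge k$ occurs, then
\begin{equation}\label{eq:impl}
\zeta_k\ge3e^{-\alpha k}\ \Rightarrow\ \pi_k\le\bar\omega_k,\qquad\qquad\zeta_k\le-3e^{-\alpha k}\ \Rightarrow\ \pi_k'\le\bar\omega_k.
\end{equation}

Call $k\ge k_0$ exceptional if $\cB_k$ occurs, or if $k<L$ and $\zeta_k\le-3e^{-\alpha k}$. Almost surely there are finitely many such indices. Let $k$ be the last one, and $k=k_0-1$ if there is none. Then $Z(s)\ge-4e^{-\alpha s}$ for $k+1\le s\le L$, provided $k+1<L$. If $k\ge k_0$ and $\cB_k$ does not occur, then $\P(\Omega_T^+\,|\,\cF_0)\le\pi_k'\le\bar\omega_k$ by (\ref{eq:impl}). Now apply Lemma~\ref{lem:decouple} with $j=k+1$; for $k+1\ge L$ its bound holds without any constraint on $Z$. This gives
$$\P(\Omega_T^+)\le Ce^{-\theta L}\Big(e^{3\theta k_0}+\sum_{k\ge k_0}e^{3\theta k}\big(\P(\cB_k)^{1/2}+\bar\omega_k\big)\Big)\le C'T^{-\theta}.$$

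\subsection{Proof of the lower bound for $d\le3$}
Let $k_0\le k_1<L$ and $G:=\{Z(s)\ge4e^{-\alpha(s-k_1)},\ k_1\le s\le L\}$. By Lemma~\ref{lem:barrier} and Proposition~\ref{prop:Q}, $\P(G)\ge c_1e^{-\theta L}$ with $c_1$ independent of $k_1$. By Lemma~\ref{lem:decouple},
$$\sum_{j\ge k_1}\P(G\cap\cB_j)\le Ce^{-\theta L}\sum_{j\ge k_1}e^{3\theta j}\,\P(\cB_j)^{1/2}.$$
Fix $k_1$ so large that this is at most $c_1e^{-\theta L}/2$ and that $\sum_{k\ge k_1}\bar\omega_k\le1/4$. By (\ref{eq:impl}), the event $G_1:=\{\sum_{k_1\le k<L}\pi_k\le1/4\}$ has probability at least $c_1e^{-\theta L}/2$.

The event $G_0:=\{\P(\Omega^+_{e^{k_1}}\,|\,\eta_0)\ge3/4\}$ does not depend on $L$. It has positive probability, since it occurs when $\eta_0\ge0$ in a large box and the expected number of ghosts reaching the origin in time from outside that box is at most $1/4$.

By Lemma~\ref{lem:couple}, $G_0$ and $G_1$ are increasing events of the independent variables $\eta_0(x)$. By Harris's inequality they are positively correlated. On their intersection, $\Omega_T^+$ has conditional probability at least $1/2$. Hence
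$$\P(\Omega_T^+)\ge\tfrac12\,\P(G_0)\,\P(G_1)\ge cT^{-\theta},$$
which completes the proof of (a).

\subsection{A recursion for $d\ge4$}
Let $V_n$ be the event that a $B$-particle is at the origin at some time in $[t_n,t_{n+1}]$. Put
$$\kappa_n:=\gamma\int_{t_n}^{t_{n+1}}\beta(v,0)\,dv,\qquad\nu_n:=h_nt_n^{-1-c_0/2},$$
so that $\sum\nu_n<\infty$. With $t=t_n$ and $s=t-2\delta$ we claim that
\begin{equation}\label{eq:hazard}
\P(V_n\,|\,\cF_s)=\kappa_n+O_\prec(ht^{-1-c_0}).
\end{equation}

Start ghosts at time $t^*$, and let $\cN$ count the $B$-ghosts that visit the origin during $[t,t+h]$. Then $\E(\cN\,|\,\cF_{t^*})=\ip\chi{b_t}$, where $\chi(x)$ is the probability of reaching $0$ from $x$ within time $h$. Here $|\chi|_1=\gamma h+O(\sqrt h)$ is the expected size of the range, and $\sum_x|x|\chi(x)\le Ch^{3/2}$. By Proposition~\ref{prop:b}, $\ip\chi{b_t}=\kappa_n+O_\prec(ht^{-1-c_0})$.

The difference $\cN-1_{V_n}$ is nonnegative. It is at most the number of ordered pairs of ghosts in which the first is counted by $\cN$, and the second either meets the first or is counted as well. By (\ref{eq:range}) and (\ref{eq:intens}), the mean of this number given $\cF_s$ is $\prec h^2/t^2$. This proves (\ref{eq:hazard}). The same two estimates show that, given $\cF_{t_{n-1}}$, a visit during $[s,t]$ has probability $\prec\delta/t$.

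For $G\in\cF_{t_k}$ put
$$E_v:=G\cap\{\eta_z(0)\ge0,\ t_k\le z\le v\},\qquad q_n:=\P(E_{t_n}\,|\,\cF_0).$$
For $n>k$ the events $E_{t_n}\setminus E_{t_{n+1}}$ and $E_s\cap V_n$ differ by a subset of $E_s\setminus E_{t_n}$. Therefore
\begin{equation}\label{eq:rec}
|q_n-q_{n+1}-\kappa_nq_n|\le\nu_nq_{n-1}+r_n,\qquad n>k.
\end{equation}
Here $r_n\ge0$ is the mean, given $\cF_0$, of the amount by which the above error terms exceed $\nu_n$. It does not depend on $k$ or $G$, and $\E r_n$ is negligible in $t_n$.

\begin{lem}\label{lem:rec}
Let $k$ be large and $N\ge1$. Suppose that nonincreasing numbers $q_n\ge0$ satisfy $q_{k+1}\ge q_k/2$ and $(\ref{eq:rec})$, where
\begin{equation}\label{eq:hyp}
0\le\kappa_n\le\sqrt{\nu_n},\qquad r_n\le\nu_nt_n^{-N}\qquad\text{for }n\ge k.
\end{equation}
Put $\hat q_n:=q_{k+1}\exp(-\sum_{k<j<n}\kappa_j)$. Then $\hat q_n/2\le q_n\le2\hat q_n$ for $n>k$, up to and including the first $n$ with $\hat q_n<2t_n^{-N}$. For all $n>k$ these bounds hold up to an additive error $4t_k^{-N}$.
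\end{lem}
\begin{proof}
As long as $q_n\ge t_n^{-N}$ and $q_{n-1}\le2q_n$, we have $q_{n+1}/q_n=\exp(-\kappa_n+O(\nu_n))\ge1/2$. Since $\sum_{n>k}\nu_n$ is small, the first claim follows by induction. The second follows by monotonicity.
\end{proof}

The lower bounds need a choice of $G$ that takes care of the early times. Given $k$, obtain $\eta_0'\ge\eta_0$ by replacing each negative value in a large box by an independent sample conditioned to be nonnegative. Then $\eta_0'$ has the law of $\eta_0$ conditioned on an event of positive probability. Couple the systems by Lemma~\ref{lem:couple}, use their joint filtration, and put $G^*:=\{\eta_v'(0)\ge0,\ v\le t_k\}$. If the box is large, then $\P(G^*)\ge0.99$. Since $\P(V_k)\to0$, for large $k$ the choice $G=G^*$ gives
\begin{equation}\label{eq:start}
\E q_{k+1}\ge0.9,\qquad\P(\Omega_{t_n}^+)\ge c\,\E q_n\quad\text{for }n\ge k.
\end{equation}

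\subsection{Proof for $d\ge5$}
Here $\kappa_n=\frac12\log(t_{n+1}/t_n)$ is not random. So $\E q_n$ satisfies (\ref{eq:rec}) with $\E r_n$ in place of $r_n$. Fix a large $k$. Lemma~\ref{lem:rec} with $N=1$ gives $\E q_n\approx t_n^{-1/2}$ whenever $\E q_{k+1}\ge1/2$. Taking for $G$ the sure event proves the upper bound in (c). Taking $G=G^*$ proves the lower bound.

\subsection{Proof for $d=4$}
We now apply Lemma~\ref{lem:rec} conditionally on $\cF_0$. For every $N$, condition (\ref{eq:hyp}) holds with probability overwhelming in $t_k$.

We start with a crude lower bound. By scaling and the ergodic theorem there is $N_0$ such that, with probability at least $0.9$, $\gamma\int_1^t\beta(v,0)\,dv\le N_0\log t$ for all $t\ge2$. Take $N=N_0+1$, a large $k$, and $G=G^*$. With probability at least $1/2$ this bound, (\ref{eq:hyp}) and $q_{k+1}\ge1/2$ all hold, and then $q_n\ge t_n^{-N_0}/4$ for all $n>k$. By (\ref{eq:start}),
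\begin{equation}\label{eq:poly}
\P(\Omega_T^+)\ge cT^{-N_0}.
\end{equation}

Fix $\tau\in(0,1)$ and a large $N$. Let $T$ and $S\approx T^\tau$ be points of the sequence $(t_n)$. Let $q(s,s')$ be the probability, given $\eta_0$, that no $B$-particle visits the origin during $[s,s']$. Put $I:=\gamma\int_S^T\beta(v,0)\,dv$. Lemma~\ref{lem:rec}, with $t_k=S$ and the sure event, shows that w.o.p.
$$ce^{-I}-CS^{-N}\le q(S,T)\le Ce^{-I}+CS^{-N}.$$
By scaling, $\E e^{-I}=\Phi(\log(T/S))$. Hence
\begin{equation}\label{eq:up4}
\P(\Omega_T^+)\le\E q(S,T)=T^{-(1-\tau)\vartheta+o(1)}.
\end{equation}

For the converse we claim that w.o.p.
$$q(0,T)\ge c\,q(0,S)\,e^{-I}-CS^{-N}\ge c'q(0,S)\,q(S,T)-C'S^{-N}.$$
If some $t_k\in[S/2,S)$ satisfies $q(0,t_{k+1})\ge q(0,t_k)/2$, this follows from Lemma~\ref{lem:rec} with $G=\Omega^+_{t_k}$, used at the times $S$ and $T$. Otherwise $q(0,S)\le2^{-cS^{1/20}}$, and the claim is trivial.

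Both $q(0,S)$ and $q(S,T)$ are increasing in $\eta_0$. Harris's inequality, (\ref{eq:poly}) and (\ref{eq:up4}) give, for $N$ large enough,
$$\P(\Omega_T^+)\ge T^{-\tau N_0-(1-\tau)\vartheta+o(1)}.$$
Let $\tau\to0$ here and in (\ref{eq:up4}). Together with Lemma~\ref{lem:vartheta} this proves (b). \hfill$\Box$

\end{document}
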